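# Global well-posedness of the KdV equation on the line driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Korteweg–de Vries equation on $\mathbb R$ with additive space-time white noise is globally well posed for all initial data in $L^2(\mathbb R)$, and for such data plus spatial white noise. The noise is neither localized nor smoothed. The solution is probabilistically strong and is pathwise unique among renormalized solutions whose one-time laws are dominated by white noise. It depends continuously on the data and is the infinite-volume limit of periodic approximations. Its law has an explicitly bounded density with respect to white noise.

## 1. Introduction

We study the real-valued equation
$$dq=\mathsf K(q)\,dt+\nu\,dW,\qquad \mathsf K(q)=-q'''+6qq',\qquad x\in\mathbb R,\tag{1}$$
where $W$ is a cylindrical Wiener process on $L^2(\mathbb R)$. The substitution $u=-3q$ gives the form $du=-(u_{xx}+u^2)_x\,dt-3\nu\,dW$.

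### Previous results

On the line, the known theory of additive forcing requires the noise to decay in space. De Bouard, Debussche and Tsutsumi [DDT] proved local existence for space-time white noise multiplied by an $L^2$ function of $x$. They proved global existence for noise $\Phi\,dW$ with $\Phi$ Hilbert–Schmidt on $L^2$, under an extra low-frequency condition. Chen and Gu [CG] and Greco, Oh and Tsugawa [GOT] removed that condition.

On the circle, Oh [Oh] proved local well-posedness of (1). Oh, Quastel and Sosoe [OQS] obtained global solutions for white-noise data, and for $L^2$ perturbations of white noise of positive variance. Chen and Gu [CG, §1] record the analogue of Oh's result on the line as open.

For the unforced equation on the line, Killip, Murphy and Vişan [KMV] constructed a flow preserving white noise. Their method uses commuting flows, and forcing destroys the commutation. They also explain that the infinite-volume limit of periodic KdV solutions was out of reach. Ouyang [Ou] recently proved intrinsic uniqueness for unforced solutions in $H^{-1}(\mathbb R)$, a space that does not contain white noise.

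We solve (1) on the line, globally in time.

### The notion of solution

Let $X=H^{-2/3}_{\rm loc}(\mathbb R)$, and let $\mu_s$ be the law on $X$ of white noise of variance $s$. Fix $\alpha,\nu\ge0$, not both zero, and put
$$\sigma(t)=\alpha+\nu^2t.$$
Filtrations satisfy the usual conditions.

A solution is as rough as white noise, so $q(t)^2$ is undefined. We therefore require Itô's formula for every local functional for which it makes sense.

Let $I$ be a bounded open interval and let $U\subset H^{-2/3}(I)$ be open. A $C^3$ function $F:U\to\mathbb R$ with bounded derivatives is an *observable* if
$$q\mapsto DF(q)[\mathsf K(q)],\qquad q\in U\cap C^\infty(\bar I),$$
extends to a bounded continuous function $\mathcal KF$ on $U$. Put $\Delta F=\sum_kD^2F[e_k,e_k]$, where $(e_k)$ is an orthonormal basis of $L^2(I)$. The sum converges uniformly, since the embedding $L^2(I)\subset H^{-2/3}(I)$ is Hilbert–Schmidt. Set $DF=0$ outside $U$.

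**Definition.** A continuous adapted $X$-valued process $q$ is an *admissible solution* of (1) if it has two properties.

1. For every observable, almost surely, whenever $q|_I$ stays in $U$ during $[s,t]$,
$$F(q(t))-F(q(s))=\int_s^t\Big(\mathcal KF+\frac{\nu^2}2\Delta F\Big)(q)\,dt'+\nu\int_s^tDF(q)\,dW.\tag{2}$$
2. There is $B<\infty$ such that, for all $t>0$ and all Borel sets $E\subset X$,
$$\mathbb P(q(t)\in E)\le e^{B/\sigma(t)}\mu_{\sigma(t)}(E)^{1/2}.\tag{3}$$

These conditions are modelled on renormalization and bounded compression in DiPerna–Lions theory [DL], and on energy solutions of the stochastic Burgers equation [GP].

### The result

Let $\Phi^\ell_t$ be the KdV flow on $\mathbb R/2\ell\mathbb Z$. On data and noise, a superscript $\ell$ denotes periodic extension from $(-\ell,\ell)$. The periodic splitting scheme with step $h\in(0,1]$ starts from $q(0)^\ell$. For $k=0,1,\dots$ and $0\le s\le h/2$, it is defined by
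$$\begin{aligned}q^{h,\ell}(kh+s)&=q^{h,\ell}(kh)+\nu\big(W^\ell(kh+2s)-W^\ell(kh)\big),\\ q^{h,\ell}(kh+\tfrac h2+s)&=\Phi^\ell_{2s}\big(q^{h,\ell}(kh+\tfrac h2)\big).\end{aligned}$$

**Theorem.** Let $u_0\in L^2(\mathbb R)$, and let $\mathsf w$ be an $\mathcal F_0$-measurable white noise of variance one.

**(a) Existence and uniqueness.** There is a global admissible solution with $q(0)=u_0+\sqrt\alpha\,\mathsf w$. It is adapted to the filtration generated by $\mathsf w$ and $W$, and its paths lie in $C([0,\infty);H^s_{\rm loc})$ for every $s<-1/2$. Two admissible solutions with the same initial value and noise are indistinguishable.

**(b) The equation.** Let $\rho\in C_c^\infty$ have integral one, and put $\rho_\eta=\eta^{-1}\rho(\cdot/\eta)$. For every $\phi\in C_c^\infty$,
$$\langle q(t)-q(0),\phi\rangle=\int_0^t\langle q,\phi'''\rangle\,ds-3\lim_{\eta\to0}\int_0^t\langle(\rho_\eta*q)^2,\phi'\rangle\,ds+\nu\langle W(t),\phi\rangle .$$
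The limit exists in probability, locally uniformly in $t$.

**(c) The law.** For $t>0$ and $1<p<\infty$,
$$\Big\|\frac{d\operatorname{Law}q(t)}{d\mu_{\sigma(t)}}\Big\|_{L^p(\mu_{\sigma(t)})}\le\exp\frac{(p-1)\|u_0\|_2^2}{2\sigma(t)}.$$

**(d) Continuous dependence.** If $u_0^n\rightharpoonup u_0$ weakly in $L^2$, the corresponding solutions converge to $q$ in probability in $C([0,\infty);X)$.

**(e) Infinite-volume limit.** In the same sense, $q^{h,\ell}\to q$ as $h\to0$ and $\ell\to\infty$, at arbitrary relative rates. If $\nu=0$, the periodic KdV solutions $\Phi^\ell_t(q(0)^\ell)$ converge to $q$.

The case $\alpha=0$ is the Cauchy problem with arbitrary deterministic $L^2$ data. By (c), $q(t)$ is exactly white noise when $u_0=0$. For any $u_0$ and $\nu>0$, its total variation distance from $\mu_{\sigma(t)}$ is $O(t^{-1/2})$.

Uniqueness is asserted among admissible solutions, not among all processes satisfying (b). We do not treat approximation by spatially mollified noise. For $\nu=0$, we do not identify our solution with that of [KMV].

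### Method

On a window of length $L$, white noise becomes small after rescaling by $\kappa\sim(\log L)^{1/3}$. A real Miura transform [Mi] then exists on that window. The local $H^{1/2}$ norm of the transformed field, at frequencies up to $L$, has a logarithmic divergence which the same rescaling makes small.

This allows a difference estimate at the $H^{-1/2}$ level with growth rate independent of $L$. A time $T_0$ rescales to $\kappa^3T_0$, so Gronwall's inequality loses $L^{CT_0}$. All errors from truncation in space and frequency are $O(L^{-c})$. Uniqueness follows for small $T_0$, and then for all times.

The balance between logarithmic growth and polynomial errors comes from work on NLS in infinite volume [Bo, BS]. The energy correction is a normal form in the spirit of [TT, BIT, KO]. Splitting appears as a heuristic in [OQS]. We combine it with hypercontractivity to reach deterministic data.

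## 2. Preliminaries

Fix an even smooth $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix $\psi\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\psi(\cdot-n)=1$. With $D=-i\partial_x$, put $S_K=\chi(D/K)$ and $\Box_n=\psi(D-n)$, and define
$$\|f\|_{M^r}=\sup_n\langle n\rangle^r\|\Box_nf\|_\infty,\qquad \|f\|_{H^{1/2}_{\rm ul}}=\sup_{j\in\mathbb Z}\|\psi(\cdot-j)f\|_{H^{1/2}}.$$
The $L^p_{\rm ul}$ norm is the supremum of the $L^p$ norms over unit intervals. Hölder seminorms use increments of length at most one.

By Bernstein's inequality, $\|f\|_{M^0}\lesssim\|f\|_\infty$ and $\|f\|_{M^{r+1}}\sim\|f\|_{M^r}+\|f'\|_{M^r}$. Convolving the sequences of block norms shows that smooth functions with bounded derivatives are multipliers of $M^r$, and that
$$\|fg\|_{M^{1-a-b}}\lesssim\|f\|_{M^{1-a}}\|g\|_{M^{1-b}}\qquad(a,b>0,\ a+b<1).\tag{4}$$
The space $H^{1/2}_{\rm ul}\cap L^\infty$ is an algebra. We also use the standard bounds
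$$\|fg\|_{H^{-3/4}}\lesssim\|f\|_{H^{1/2}_{\rm ul}}\|g\|_{H^{-1/2}},\qquad\|fg\|_{H^{-1/4}}\lesssim\|f\|_{C^{1/3}}\|g\|_{H^{-1/4}}.\tag{5}$$
The first follows from $H^{1/2}\cdot H^{3/4}\subset H^{1/2}$ by localization and duality.

Besides standard Gaussian estimates and stochastic calculus, we use four results.

* **(T1)** [KT]. The smooth periodic KdV flow extends to a continuous map from $H^{-2/3}(\mathbb R/2\ell\mathbb Z)$ to $C([0,T];H^{-2/3})$, for every $T$.
* **(T2)** [QV]; see also [KMV] and [OQS, §1.2]. This flow preserves periodic white noise of every variance. The mean-zero statement implies the general one by Galilean invariance, and scaling changes the period.
* **(T3)** [Ne]. Suppose a random distribution has density $f$ with respect to white noise of variance $s>0$. Add independent white noise of variance $s'-s$. The resulting density $g$, with respect to white noise of variance $s'$, satisfies $\|g\|_{L^{1+\eta s'}}\le\|f\|_{L^{1+\eta s}}$ for all $\eta>0$. This is Nelson's inequality with correlation $\sqrt{s/s'}$.
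* **(T4)** [GK, Lemma 1.1]. A sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further subsequence whose joint laws converge to a measure on the diagonal.

To treat solutions and approximations together, set $\theta_0(t)=t$. For $h>0$, let $\theta_h(0)=0$, with $\dot\theta_h=2$ on the first half of each interval $[kh,(k+1)h]$ and $\dot\theta_h=0$ on the second half. Thus $t\le\theta_h(t)\le t+h$.

For $h\in[0,1]$ and $\ell\in[1,\infty]$, an *$(h,\ell)$-solution* is a continuous $X$-valued process, adapted to $(\mathcal F_{\theta_h(t)})$, with the following properties. For $I\subset(-\ell,\ell)$, it satisfies (2) in the form
$$dF(q)=\Big((2-\dot\theta_h)\mathcal KF+\frac{\nu^2}{2}\dot\theta_h\Delta F\Big)(q)\,dt+\nu DF(q)\,d(W\circ\theta_h).\tag{6}$$
For events depending only on $q(t)|_{(-\ell,\ell)}$, it satisfies (3) with $\sigma(\theta_h(t))$ in place of $\sigma(t)$. Admissible solutions are exactly the $(0,\infty)$-solutions.

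## 3. A local Miura transform

Let $L$ be large and $I=(-9L,9L)$. Constants implied by $\lesssim$ are independent of $L$. Let $\omega\ge0$ be a translate of a fixed smooth bump of integral one, supported in $(-9L,-9L+1)$.

For $\|v\|_{L^2_{\rm ul}(I)}\le1/4$, put
$$e_v(x,y)=\exp\Big(-2\int_y^x(1+v)\Big).$$
Then $e_v(x,y)\lesssim e^{-\frac32(x-y)}$ for $x\ge y$. Let $k_v$ be the multiple of $e_v(\cdot,-9L)$ with $\langle\omega,k_v\rangle=1$. The problem
$$(\partial+2+2v)w=f,\qquad\langle\omega,w\rangle=0$$
has the unique solution $w=G_vf$, where
$$G_v(x,y)=1_{y<x}\,e_v(x,y)-k_v(x)\int_y^{9L}\omega(x')e_v(x',y)\,dx'.\tag{7}$$
The second term vanishes unless $y<-9L+1$. Both it and $k_v(x)$ are $O(e^{-\frac32(x+9L)})$. In particular, $|G_v(x,y)|\lesssim e^{-|x-y|}$.

Hence $G_0:L^1_{\rm ul}\to L^\infty$ and $G_0:L^2(I)\to H^1(I)$ have norms $O(1)$. The map $\partial+2:H^{1/3}(I)\to H^{-2/3}(I)$ is onto, with kernel spanned by $e^{-2x}$. So $G_0$ also extends boundedly from $H^{-2/3}(I)$ to $H^{1/3}(I)\subset L^6(I)$.

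For a small absolute constant $\varrho_0$, define
$$z=G_0q,\qquad U=\{q\in H^{-2/3}(I):\|z\|_{L^2_{\rm ul}}<\varrho_0\}.$$
For $q\in U$, contraction in $L^2_{\rm ul}$ solves $v=z-G_0(v^2)$, with $\|v\|_{L^2_{\rm ul}}\le2\|z\|_{L^2_{\rm ul}}\le1/4$. Thus
$$q=v'+2v+v^2,\qquad\langle\omega,v\rangle=0.$$
The contraction also works on a complex ball of twice the radius. Therefore $q\mapsto v\in L^2(I)$ is smooth on $U$, with bounded derivatives. As a map into $L^6(I)$, it is continuous and bounded on bounded sets. From $(v-z)'=-2(v-z)-v^2$ we obtain
$$\|v-z\|_\infty\lesssim\|v\|^2_{L^2_{\rm ul}},\qquad\|v-z\|_{W^{1,\infty}}\lesssim\|z\|_\infty^2.\tag{8}$$

Differentiating the relation between $q$ and $v$ gives
$$Dv[f]=G_vf,\qquad D^2v[f,f]=-2G_v\big((G_vf)^2\big).$$
For smooth $v$, direct expansion gives the Miura–Gardner identity
$$\mathsf K(v'+2v+v^2)=(\partial+2+2v)\mathsf V(v),\qquad\mathsf V(v)=-v'''+(6v^2+2v^3)'.\tag{9}$$
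Consequently $Dv[\mathsf K(q)]=\mathsf V(v)-k_v\langle\omega,\mathsf V(v)\rangle$. As a distribution, this depends continuously on $v\in L^6$. Thus, for $\phi\in C_c^\infty(I)$, the function $\langle v,\phi\rangle$ is an observable on every bounded open subset of $U$.

By (2), as long as an admissible solution stays in $U$,
$$dv=\big(\mathsf V(v)+R(v)\big)\,dt+\nu G_v\,dW\quad\text{in }H^{-3}(I),\tag{10}$$
where
$$R(v)=-k_v\langle\omega,\mathsf V(v)\rangle-\nu^2G_v\Gamma_v,\qquad\Gamma_v(x)=\int_IG_v(x,y)^2\,dy.$$
For an $(h,\ell)$-solution with $\ell\ge9L$, the drift terms and the quadratic variation acquire deterministic factors in $[0,2]$.

## 4. A priori bounds

Fix $\epsilon=10^{-3}$. Everything in this section also holds for any smaller positive $\epsilon$. Introduce the nested cutoffs
$$\varphi=\chi(x/L),\qquad\zeta=\chi(x/2L),\qquad\zeta_1=\chi(x/4L),$$
and the norm
$$\|w\|_Y=\|w\|_{C^{1/2-\epsilon}(I)}+\|\zeta_1w\|_{M^{1-\epsilon}}+\|S_L(\zeta w)\|_{H^{1/2}_{\rm ul}}.$$
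Define $Y_+$ in the same way with $\epsilon/2$ in place of $\epsilon$. Then
$$\|w\|_Y\le\|w\|_{Y_+}\lesssim\min\big(\|w\|_{H^1(I)},\|w\|_{W^{1,\infty}(I)}\big).\tag{11}$$

**Lemma 1.** There are constants $c,C>0$ such that $\mu_1(\|G_0q\|_{Y_+}>a)\le e^{-ca^2}$ for $a\ge C\sqrt{\log L}$.

*Proof.* By (11), the seminorm $\|G_0q\|_{Y_+}$ is $O(1)$-Lipschitz in Cameron–Martin directions. By Gaussian concentration, it suffices to bound its mean by $C\sqrt{\log L}$. Each of its three parts is a supremum of local seminorms over spatial cells of bounded length. Let $z=G_0q$.

The variances of $z(x)$ and $z(x)-z(y)$ are $O(1)$ and $O(|x-y|)$. By Kolmogorov's criterion, the Hölder norm on a cell has mean $O(1)$.

The function $e^{-inx}\Box_n(\zeta_1z)$ and its derivative have standard deviation $O(\langle n\rangle^{-1})$. By Sobolev embedding, its supremum on a cell has $L^p(\mu_1)$ norm $O_p(\langle n\rangle^{-1})$. Summing $p$-th powers in $n$, with $p>2/\epsilon$, shows that the second local seminorm has mean $O(1)$.

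The third local seminorm has mean square at most
$$C\|\psi(\cdot-j)S_L\|^2_{{\rm HS}(H^1,H^{1/2})}\lesssim\int_{|\xi|\le2L}\langle\xi\rangle^{-1}d\xi\lesssim\log L.$$

For cells centred at $|j|>10L$, rapid decay of the convolution kernels makes the means $O(j^{-2})$. There are $O(L)$ remaining cells. Concentration for each local seminorm and a union bound finish the proof. ∎

Let $q$ be an $(h,\ell)$-solution, and fix $0\le t_0<T$. For a large constant $C_0$, set
$$\Theta=1+B+\nu+\sigma(T+1),\qquad\kappa^3=C_0\Theta\log L,$$
$$\tilde q(t,x)=\kappa^{-2}q(t_0+\kappa^{-3}t,\kappa^{-1}x),\qquad0\le t\le\tilde T:=\kappa^3(T-t_0).$$
We take $L$ large enough that $\tilde T\le L$, and assume $\ell\ge9L$.

Scaling maps observables to observables. The process $\tilde q$ therefore obeys the same equation, with a rescaled Wiener process, again denoted $W$, and noise strength $\tilde\nu=\kappa^{-3}\nu$. For $t>0$ and events on $I$,
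$$\mathbb P(\tilde q(t)\in E)\le e^{\tilde B/\tilde\sigma(t)}\mu_{\tilde\sigma(t)}(E)^{1/2},\qquad\tilde\sigma(t),\ \tilde B,\ \tilde\nu\le\frac1{C_0\log L}.\tag{12}$$
Here $\tilde B=\kappa^{-3}B$ and $\tilde\sigma(t)=\kappa^{-3}\sigma(\theta_h(t_0+\kappa^{-3}t))$. From now on, $z$ and $v$ are associated with $\tilde q$, and (10) is used with $\tilde\nu$.

**Proposition 2.** For every sufficiently small $\varrho>0$ there is $C_0=C_0(\varrho)$ such that the following holds with probability $1-O(L^{-1})$. For all $s,t\in[0,\tilde T]$ with $|t-s|\le1$,
$$\|z(t)\|_{L^2_{\rm ul}}<\varrho_0/2,\qquad\|v(t)\|_Y\le3\varrho,\qquad\|v(t)-v(s)\|_{H^{-3}(I)}\lesssim L|t-s|^{1/3}.$$

*Proof.* There is $\vartheta=\vartheta(\epsilon)>0$ such that
$$\|w\|_Y\lesssim L^4\|w\|_{H^{-3}(I)}^\vartheta\|w\|_{Y_+}^{1-\vartheta}.\tag{13}$$
For the last two parts of the norm this follows from Bernstein's inequality. For the first, averaging against a bump of width $\eta\le1$ inside $I$ gives $\|w\|_\infty\lesssim\eta^{-4}\|w\|_{H^{-3}}+\eta^{1/3}\|w\|_{Y_+}$. Optimize in $\eta$ and interpolate Hölder norms.

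Fix $m\ge15/\vartheta$. By Lemma 1 and (12), if $C_0$ is large, then for all integers $j\ge1$,
$$\mathbb P(\|z(t)\|_{Y_+}>j\varrho)\le\exp\frac{\tilde B-cj^2\varrho^2/2}{\tilde\sigma(t)}\le L^{-2mj}.$$
This extends to $t=0$ by path continuity and lower semicontinuity of the norm. By Fubini's theorem and Markov's inequality, with probability $1-O(L^{-1})$,
$$\|z(0)\|_{Y_+}\le\varrho,\qquad\big|\{t\le\tilde T:\|z(t)\|_{Y_+}>j\varrho\}\big|\le L^{-mj}\quad\text{for all }j\ge1.\tag{14}$$

Let $\tau_0$ be the first time that $\|z\|_{L^2_{\rm ul}}\ge\varrho_0/2$, capped at $\tilde T$. On $[0,\tau_0]$, (8) and (11) show that $\|z\|_{Y_+}\le j\varrho$ implies $\|v\|_{Y_+}\le2j^2\varrho$.

The drift in (10) has $H^{-3}$ norm $O(L^{1/2}(1+\|v\|_\infty^3))$. On the event (14), its norm in $L^2([0,\tau_0];H^{-3})$ is therefore $O(L)$. The stopped martingale part $\mathsf M$ satisfies $\mathbb E\|\mathsf M_t-\mathsf M_s\|_2^8\lesssim L^4|t-s|^4$. Kolmogorov's criterion now gives the asserted time modulus on $[0,\tau_0]$, outside another event of probability $O(L^{-1})$.

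Fix $t\le\tau_0$. By (14), we can choose $t_j\in[0,t]$ with $t-t_j\le2L^{-mj}$ and $\|v(t_j)\|_{Y_+}\le2j^2\varrho$, taking $t_j=0$ when $t\le2L^{-mj}$. By (13), for large $L$,
$$\sum_{j\ge1}\|v(t_{j+1})-v(t_j)\|_Y\le C\sum_{j\ge1}j^2L^{4+\vartheta-5j}\le\varrho.$$
Hence $\|v(t)\|_Y\le3\varrho$. By (8), $\|z(t)\|_{L^2_{\rm ul}}<\varrho_0/2$ if $\varrho$ is small. This holds at $t=\tau_0$, so $\tau_0=\tilde T$. ∎

By Arzelà–Ascoli, these bounds place $v$ in a fixed compact subset of $C([0,\tilde T];C^{1/2-2\epsilon}(\bar I))$. They therefore place $\tilde q$ in a fixed compact subset of $C([0,\tilde T];H^{-1/2-3\epsilon}(I))$. Since $L/\kappa\to\infty$, we obtain:

**Corollary 3.** Admissible solutions have the path regularity stated in (a). Any sequence of $(h_n,\ell_n)$-solutions with $\ell_n\to\infty$ and a common $B$ is tight in $C([0,\infty);X)$.

## 5. Pathwise uniqueness

Let $q_1,q_2$ be admissible solutions with the same noise and with $q_1(t_0)=q_2(t_0)$. Rescale both as above, with a common $B$. The small absolute constant $\varrho$ is fixed in Section 5.4. The implicit constants below do not depend on $\varrho$, $C_0$, $\Theta$ or $t_0$.

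Let $\tau$ be the first time that $\|z_j\|_{L^2_{\rm ul}}\ge\varrho_0/2$ or $\|v_j\|_Y>3\varrho$ for some $j\in\{1,2\}$, capped at $\tilde T$. By Proposition 2,
$$\mathbb P(\tau<\tilde T)\lesssim L^{-1}.\tag{15}$$
If $\tau>0$, lower semicontinuity gives $\|v_j\|_Y\le3\varrho$ on all of $[0,\tau]$. If $\tau=0$, we set $v_1=v_2=0$. All pathwise estimates in this section are on $[0,\tau]$.

### 5.1. The localized equations

Put
$$f_j=\zeta v_j,\quad p=f_1+f_2,\quad\delta=f_1-f_2,\quad u=\varphi\delta,\quad\mathsf c=\tfrac32p(p+4)+\tfrac12\delta^2.$$
Then $u(0)=0$ and $\mathsf c\delta=6(f_1^2-f_2^2)+2(f_1^3-f_2^3)$. With $r=1/2-2\epsilon$, the Hölder bound gives
$$\|f_j\|_{H^r}+\|u\|_{H^r}\lesssim L^{1/2},\qquad\|\varphi'\delta\|_{H^r}\lesssim L^{-1/2}.\tag{16}$$
Equation (10) yields
$$du=\big[-u'''+(\mathsf cu)'+3(\varphi'\delta)''+\mathsf R_u\big]dt+\Sigma_u\,dW,\tag{17}$$
where $\Sigma_u=\tilde\nu\varphi(G_{v_1}-G_{v_2})$ and
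$$\mathsf R_u=-3(\varphi''\delta)'+\varphi'''\delta-\varphi'\mathsf c\delta+\varphi\big(R(v_1)-R(v_2)\big).$$

Similarly, $f=\zeta v$, with $v=v_1$ or $v_2$, satisfies
$$df=\big[-f'''+3(\zeta'v)''+\mathsf R_f\big]dt+\Sigma_f\,dW,\tag{18}$$
where $\Sigma_f=\tilde\nu\zeta G_v$ and $\mathsf R_f=\zeta(6v^2+2v^3)'-3(\zeta''v)'+\zeta'''v+\zeta R(v)$.

We view a kernel $\Sigma(x,y)$ as an $L^2_y$-valued function of $x$. Then
$$\|f\|_{M^{1-\epsilon}}\lesssim\varrho,\quad\|\mathsf R_f\|_{M^{-3\epsilon}}\lesssim1,\quad\|(\zeta'v)''\|_{M^{-1-\epsilon}}\lesssim L^{-1},\quad\|\Sigma_f\|_{M^1(L^2_y)}\lesssim1.\tag{19}$$
The first three bounds follow from $\|\zeta_1v\|_{M^{1-\epsilon}}\le3\varrho$, from (4), and from $\|R(v)\|_\infty\lesssim1$. For the last, use
$$\partial(\zeta G_v)=\zeta\,{\rm Id}+\big(\zeta'-2\zeta(1+v)\big)G_v.$$
The kernels of $G_v$ and of $\Box_n\zeta$ are uniformly bounded in $L^\infty_xL^2_y$.

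We measure $u$ in a truncated $H^{-1/2}$ norm. Set
$$N=L^{9/20},\qquad\lambda(\xi)=\langle\xi\rangle^{-1/2}\langle\xi/N\rangle^{-3},\qquad\|u\|_*=\|\lambda(D)u\|_2,$$
$$A=\lambda(D)^2\partial_x,\qquad\mathcal D=\|u\|_*+L^{-1/50}.$$

**Lemma 4.** The following estimates hold.

1. $\|u\|_{H^{-3/4}}\lesssim\mathcal D$.
2. $|\langle\lambda(D)^2u,(\varphi'\delta)''\rangle|\lesssim\mathcal D^2$.
3. $\|\Sigma_u\|_{L^2_{x,y}}+\|\mathsf R_u\|_*+\|\mathsf R_u\|_{H^{-1}}\lesssim\mathcal D$.
4. $\|fAu\|_{H^{-3/4}}\lesssim\mathcal D$ for $f\in\{p,p+4,\delta\}$.

*Proof.* (1) Frequencies at most $N$ are controlled by $\|u\|_*$. By (16), the others contribute at most a constant times
$$L^{1/2}N^{-3/4-r}\le L^{-1/50}.\tag{20}$$

(2) Split the frequency integral at $N_1=L^{19/40}$. By (16), the two parts are bounded by constants times
$$\|u\|_*N_1^{3/2-r}L^{-1/2}\le\|u\|_*L^{-1/50}\qquad\text{and}\qquad N^6N_1^{-5-2r}\le L^{-1/25}.$$

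(3) We have $\varphi(x)\int_{x-s}^x(v_1-v_2)=\int_{x-s}^xu+O(s^2/L)$. Formula (7) therefore gives
$$\varphi(x)|G_{v_1}-G_{v_2}|(x,x-s)\lesssim1_{s>0}\,e^{-s}\Big(\Big|\int_{x-s}^xu\Big|+L^{-1}1_{|x|\le2L}\Big).$$
By Plancherel, $\|\int_{x-s}^xu\|_{L^2_x}\lesssim(1+s)\|u\|_{H^{-1}}$. Hence $\varphi(G_{v_1}-G_{v_2})$ has norm $O(\mathcal D)$ in both $L^2_xL^2_y$ and $L^2_xL^1_y$. This bounds $\Sigma_u$ and also gives $\|\varphi(\Gamma_{v_1}-\Gamma_{v_2})\|_2\lesssim\mathcal D$. Next,
$$\begin{aligned}\varphi(G_{v_1}\Gamma_{v_1}-G_{v_2}\Gamma_{v_2})={}&\varphi(G_{v_1}-G_{v_2})\Gamma_{v_1}+G_{v_2}\varphi(\Gamma_{v_1}-\Gamma_{v_2})\\&+[\varphi,G_{v_2}](\Gamma_{v_1}-\Gamma_{v_2}).\end{aligned}$$
The first two terms are $O(\mathcal D)$ in $L^2$, and the last is $O(L^{-1})$ pointwise on $I$. The terms of $\mathsf R_u$ containing $k_{v_j}$ are exponentially small. Its remaining terms are $O(L^{-1/2})$ in both norms, because $|\xi|\lambda(\xi)\lesssim N^{1/2}$.

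(4) We have $\|Au\|_{H^{-1/2}}\le\|u\|_*$ and $\|Au\|_2\lesssim N^{1/2}\|u\|_*$. Apply (5) to $(S_Lf)Au$. For the remainder, use $\|f-S_Lf\|_\infty\lesssim L^{-r}\le N^{-1/2}$. ∎

### 5.2. Differences of powers

The product $pu$ has a borderline interaction between high frequencies. Estimating its tail by size would give about $L^{1/2}/N$, which is large. We use instead that the two solutions are dominated by white noise of the same variance, so the leading parts of their tails cancel.

**Lemma 5.** There is a process $Z\ge0$, with $\mathbb EZ(t)^2\lesssim L^{-1/8}$ for $0<t\le\tilde T$, such that
$$\|pu\|_{H^{-3/4}}+\|\mathsf cu\|_{H^{-3/4}}\lesssim\mathcal D+Z.$$

*Proof.* It suffices to estimate $\varphi(f_1^k-f_2^k)$ for $k=2,3$. For a function $w$ on $I$, put
$$f=\zeta w,\quad g=S_{N/8}f,\quad\bar f=S_Nf,\quad\mathsf h=f-g,\quad\bar{\mathsf h}=\bar f-g,\quad Q(w)=\mathsf h^2-\bar{\mathsf h}^2.$$
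Then
$$\begin{aligned}f^2&=\bar f^2+Q(w)+2g(f-\bar f),\\ f^3&=\bar f^3+3gQ(w)+3g^2(f-\bar f)+\mathsf h^3-\bar{\mathsf h}^3.\end{aligned}$$
We apply these identities with $w=v_j$.

*Small terms.* The functions $g(f-\bar f)$ and $g^2(f-\bar f)$ have frequencies at least $N/2$. Their $H^{-3/4}$ norms are controlled by (20). The two cubes $\mathsf h^3$ and $\bar{\mathsf h}^3$ have $L^2$ norm $O(L^{1/2}N^{-3r})$. By (8), $\zeta(v_j-z_j)$ is bounded in $W^{1,\infty}$, so
$$\|Q(v_j)-Q(z_j)\|_2\lesssim L^{1/2}N^{-1-r}.$$
All these errors are $O(L^{-1/50})$.

*Low frequencies.* For $K\ge1$, we have $\|[\varphi,S_K]\delta\|_2\lesssim L^{-1}\|\delta\|_2\lesssim L^{-1/2}$. Hence $\|\varphi S_N\delta\|_{H^{-1/2}}\lesssim\mathcal D$. The functions $\bar f_j=S_NS_Lf_j$ are bounded in the algebra $H^{1/2}_{\rm ul}\cap L^\infty$. Factoring the difference and applying (5) gives
$$\|\varphi(\bar f_1^k-\bar f_2^k)\|_{H^{-3/4}}\lesssim\mathcal D.$$

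*The quadratic tail.* Let $\bar Q(t,x)$ be the mean of $Q(G_0q)(x)$ under $\mu_{\tilde\sigma(t)}$. It is the same for both solutions. Define
$$Z_j=\|\varphi(Q(z_j)-\bar Q)\|_{H^{-1/4}},\qquad Z=Z_1+Z_2.$$
By (5), replacing $Q(z_j)$ by $\bar Q$ costs $O(Z)$. The function $\bar Q$ then cancels in the difference of squares. In the difference of cubes it leaves $3\bar Q\varphi S_{N/8}\delta$. We show below that $|\bar Q|\lesssim N^{-1}$, so this term has $L^2$ norm $O(N^{-1/2}\mathcal D)$.

It remains to estimate $\bar Q$ and $Z_j$. Take $w=G_0q$. The linear map $q\mapsto\mathsf h$ has norm $O(N^{-1})$ from $L^2$ to $L^2$, and norm $O(N^{-1/2})$ from $L^2$ to $L^\infty$. Under $\mu_1$, the covariance $\mathsf C$ of $\mathsf h$ therefore satisfies
$$|\mathsf C(x,x')|\lesssim N^{-1},\qquad\int\mathsf C(x,x')^2\,dx'\lesssim N^{-3}.$$
The same holds for $\bar{\mathsf h}$, so $|\bar Q|\lesssim N^{-1}$. The kernel of $\langle D\rangle^{-1/2}$ is $O(|x|^{-1/2})$. Wick's formula, with the integral split at $|x-x'|=1/N$, gives
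$$\mathbb E_{\mu_1}\|\varphi(\mathsf h^2-\mathbb E_{\mu_1}\mathsf h^2)\|^2_{H^{-1/4}}\lesssim\int_{|x|\le2L}\int\frac{\mathsf C(x,x')^2}{|x-x'|^{1/2}}\,dx'dx\lesssim LN^{-5/2}=L^{-1/8}.$$
Again the same holds for $\bar{\mathsf h}$.

A Hilbert-valued second Gaussian chaos has exponential tails on the scale of its $L^2$ norm. Since $Q$ is quadratic, (12) implies
$$\mathbb P(Z_j>aL^{-1/16})\lesssim\exp\frac{\tilde B-ca}{\tilde\sigma(t)}\le e^{-ca/2}\qquad(a\ge2/c).$$
Here we used $\tilde B,\tilde\sigma\le1$. Integration in $a$ completes the proof. ∎

### 5.3. The normal form

For a smooth symbol $b$ on the hyperplane $\xi_1+\xi_2+\xi_3+\xi_4=0$, let $\Lambda_b(f,g,u,w)$ be the associated quadrilinear form, normalized by $\Lambda_1=\int fguw$. We evaluate these forms by summing over unit frequency blocks.

A block with indices $n_1,\dots,n_4$ vanishes unless $|\sum n_i|\le3$. Moreover,
$$|\Lambda_b(\Box_{n_1}f,\Box_{n_2}g,\Box_{n_3}u,\Box_{n_4}w)|\lesssim\|b\|_{C^4(\mathcal C)}\|\Box_{n_1}f\|_\infty\|\Box_{n_2}g\|_\infty\|\Box_{n_3}u\|_2\|\Box_{n_4}w\|_2,\tag{21}$$
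where $\mathcal C$ is the cube of side four centred at $(n_2,n_3,n_4)$, in the variables $(\xi_2,\xi_3,\xi_4)$. To prove this, cut $b$ off to $\mathcal C$ and write it as the Fourier transform of an integrable function. Then apply Hölder's inequality to the resulting products of translates.

By Cauchy–Schwarz, (21) and the next lemma remain valid when two arguments are $L^2_y$-valued and are paired in $L^2_y$.

Put $a(\xi)=\xi\lambda(\xi)^2$. This function is odd and satisfies $|a^{(k)}(\xi)|\lesssim\langle\xi\rangle^{1-k}\lambda(\xi)^2\le\langle\xi\rangle^{-k}$. Symmetrization gives
$$\int fg\,uAu=\Lambda_{b_0}(f,g,u,u),\qquad b_0=\tfrac i2\big(a(\xi_3)+a(\xi_4)\big).$$
Let $\beta=\xi_1+\xi_3$ and $\gamma=\xi_2+\xi_3$. On the hyperplane,
$$\Omega:=\xi_1^3+\xi_2^3+\xi_3^3+\xi_4^3=3(\xi_3+\xi_4)\beta\gamma.$$
Define $\Lambda=\Lambda_{b_1}$, where
$$b_1=\frac{a(\xi_3)+a(\xi_4)}{6(\xi_3+\xi_4)}\cdot\frac{1-\chi(\beta)}\beta\cdot\frac{1-\chi(\gamma)}\gamma.$$
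This symbol is smooth, real and even. It is symmetric in $(\xi_1,\xi_2)$ and in $(\xi_3,\xi_4)$. It satisfies
$$i\Omega b_1=b_0-b_{\rm res},\qquad b_{\rm res}=b_0\big(\chi(\beta)+\chi(\gamma)-\chi(\beta)\chi(\gamma)\big).\tag{22}$$

**Lemma 6.** If $\|g\|_{M^{1-3\epsilon}}\lesssim1$, then
$$|\Lambda(f,g,u,w)|\lesssim\|f\|_{M^{1-3\epsilon}}\|u\|_{H^{-7/4}}\|w\|_{H^{-3/4}},\tag{23}$$
$$|\Lambda(f,g,u,u)|\lesssim\|f\|_{M^{-3\epsilon}}\|u\|^2_{H^{-3/4}},\tag{24}$$
$$|\Lambda(f,g,u,u)|\lesssim\|f\|_{M^{-1-3\epsilon}}\|u\|_{H^{1/4}}\|u\|_{H^{-3/4}}.\tag{25}$$
In each case the block sum converges absolutely.

*Proof.* The first factor of $b_1$ and its derivatives are $O((\langle\xi_3\rangle+\langle\xi_4\rangle)^{-1})$. If $|\xi_3+\xi_4|\ge(\langle\xi_3\rangle+\langle\xi_4\rangle)/10$, this follows by differentiating the quotient. Otherwise, write the factor as $\frac16\int_0^1a'(-\xi_4+s(\xi_3+\xi_4))\,ds$.

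Write $(n_2,n_3,n_4)=(n,k,l)$ and $J=\langle k\rangle+\langle l\rangle$. Suppose $\|f\|_{M^{1-j-3\epsilon}}\le1$, with $j\in\{0,1,2\}$. By (21), the total coefficient of $\|\Box_ku\|_2\|\Box_lw\|_2$ is at most a constant times
$$\frac1J\sum_n\frac{\langle n+k+l\rangle^{j+3\epsilon}\langle n\rangle^{3\epsilon}}{\langle n\rangle\langle n+k\rangle\langle n+l\rangle\langle n+k+l\rangle}\lesssim\frac{J^{j-1+8\epsilon}}{\langle k\rangle\langle l\rangle}\sum_\pm\langle k\pm l\rangle^{-1-\epsilon}.\tag{26}$$

To verify (26), note first that the range $|n|>4J$ contributes $O(J^{j-4+6\epsilon})$, which is acceptable. In the remaining range the numerator is $O(J^{j+6\epsilon})$. Choose the point of $\{0,-k,-l,-k-l\}$ nearest to $n$. Its distances from the other three points are $|k|$, $|l|$, and one of $|k\pm l|$. The distance from $n$ to each of those points is at least half as large. The factor belonging to the nearest point sums to $O(\log J)$. This proves (26).

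Convolution with $\langle k\rangle^{-1-\epsilon}$ is bounded on $\ell^2$. For $j=0$, use $J^{-1+8\epsilon}\le\langle k\rangle^{-3/4}$. For $j=1,2$, use $J^{8\epsilon}\lesssim\langle k\rangle^{1/4}\langle l\rangle^{1/4}$. The three estimates follow. ∎

**Lemma 7.** For $(f,g)=(p,p+4)$ and for $(f,g)=(\delta,\delta)$,
$$|\Lambda_{b_{\rm res}}(f,g,u,u)|\lesssim\mathcal D(\mathcal D+Z).$$

*Proof.* In the part containing $\chi(\beta)\chi(\gamma)$, the indices satisfy $n_1,n_2=-n_3+O(1)$ and $n_4=n_3+O(1)$. By (21), this part is bounded by
$$C\sum_k\langle k\rangle^{-2+2\epsilon}\|\Box_ku\|_2^2\lesssim\mathcal D^2.$$
The other two parts sum to
$$\langle S_1(fu),gAu\rangle+\langle S_1(gu),fAu\rangle.$$
For $(p,p+4)$, Lemmas 4 and 5 bound this by $C\mathcal D(\mathcal D+Z)$.

For $(\delta,\delta)$, it equals
$$2\Lambda_{b_0}\big(S_1(\delta^2),1,u,u\big)+2\big\langle[S_1,\varphi]\delta^2,\delta Au\big\rangle.$$
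The first term involves only blocks with $n_3+n_4=O(1)$. Since $a$ is odd, $b_0$ and its derivatives are $O(\lambda(n_3)^2)$ there. By (21), that term is $O(\|u\|_*^2)$. For the second term, combine
$$\|[S_1,\varphi]\delta^2\|_{H^1}\lesssim L^{-1}\|\delta^2\|_2\lesssim L^{-1/2}$$
with Lemma 4(4). ∎

### 5.4. The energy estimate

Define
$$\mathcal E=\|u\|_*^2+3\Lambda(p,p+4,u,u)+\Lambda(\delta,\delta,u,u).$$
By (19), (23) and Lemma 4, $|\mathcal E-\|u\|_*^2|\lesssim\varrho\mathcal D^2$. Fix $\varrho$ so small that
$$\|u\|_*^2\le2\mathcal E+L^{-1/25}.\tag{27}$$
This also fixes $C_0$.

We apply Itô's formula to $\mathcal E$ up to time $\tau$. For the first term this is legitimate because $\lambda(D)$ maps $H^{-3}$ to $L^2$. For the corrections, apply it to each block, take expectations, and then sum. The blocks are Itô processes with bounded coefficients, so the martingale terms have mean zero. The Airy terms converge absolutely, since by (21) and (22) their block sums are bounded by
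$$C\sum_{k,l}\langle k+l\rangle^{-1+2\epsilon}\|\Box_ku\|_2\|\Box_lu\|_2\lesssim\|u\|_{H^{1/4}}^2.$$
Lemma 6 gives absolute convergence of all other terms.

The drift consists of the following contributions.

1. **The quadratic energy.** By (17) and Lemma 4, its drift is
$$-\int\big(3p(p+4)+\delta^2\big)uAu+O(\mathcal D^2).$$
2. **The Airy terms in the corrections.** These replace $b_1$ by $i\Omega b_1$. By (22), they cancel the integral in item 1 and leave the terms bounded in Lemma 7.
3. **The remaining drift of $u$.** By (16) and Lemmas 4 and 5,
$$\|(\mathsf cu)'+3(\varphi'\delta)''+\mathsf R_u\|_{H^{-7/4}}\lesssim\mathcal D+Z.$$
By (23), its contribution is $O(\mathcal D(\mathcal D+Z))$.
4. **The remaining drifts of $p$ and $\delta$.** By (19) and (24), the terms $\mathsf R_f$ contribute $O(\mathcal D^2)$. By (25) and (16), the terms $(\zeta'v)''$ contribute $O(L^{-1}L^{1/2}\mathcal D)=O(\mathcal D^2)$.
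5. **The quadratic covariations.** Two arguments of $\Lambda$ are replaced by their noise kernels and paired in $L^2_y$. The kernels of $p$ and $\delta$ are bounded in $M^1(L^2_y)$, and $\|\Sigma_u\|_{L^2_{x,y}}\lesssim\mathcal D$. The vector-valued form of (23) bounds every such term by $C\mathcal D^2$.

Thus the drift is $O(\mathcal D^2+Z^2)$. Since $\mathcal E(0)=0$, inequality (27), Lemma 5 and Gronwall's inequality give an absolute constant $C_1$ such that
$$\mathbb E\|u(t\wedge\tau)\|_*^2\lesssim e^{C_1t}L^{-1/25}.\tag{28}$$

Set $T_0=(50C_0C_1\Theta)^{-1}$. For $t\le\kappa^3T_0$, the right side of (28) is at most $L^{-1/50}$. On $(-L,L)$ and up to time $\tau$,
$$\tilde q_1-\tilde q_2=u'+2u+pu,$$
and the right side has $H^{-2}$ norm $O(\mathcal D+Z)$.

Fix $\phi\in C_c^\infty$ and $t\in(t_0,\min(t_0+T_0,T)]$. Undoing the scaling gives, for large $L$,
$$\mathbb E\Big[1_{\{\tau=\tilde T\}}\,|\langle q_1(t)-q_2(t),\phi\rangle|^2\Big]\le C_\phi\,\kappa^3L^{-1/50}.$$
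The right side tends to zero as $L\to\infty$. Together with (15), this shows that $q_1(t)=q_2(t)$ almost surely.

The step $T_0$ does not depend on $t_0\in[0,T)$. Finitely many iterations and path continuity give $q_1=q_2$ on $[0,T]$. Since $T$ is arbitrary, pathwise uniqueness is proved. ∎

## 6. Existence and convergence

**Proposition 8.** Let $q_n$ be $(h_n,\ell_n)$-solutions with the same noise and a common $B$. Suppose that $h_n\to0$, $\ell_n\to\infty$, and $q_n(0)$ converges in probability in $X$. Then $q_n$ converges in probability in $C([0,\infty);X)$ to an admissible solution.

*Proof.* Take two subsequences $q_n,q_{n'}$. By Corollary 3 and Skorokhod's theorem, after passing to a further subsequence and changing the probability space, $(q_n,q_{n'},W_n)$ converges almost surely to some $(q,\hat q,W)$. Here each $W_n$ is a copy of the noise.

The increments of $W_n$ after time $t+\max(h_n,h_{n'})$ are independent of the triple up to time $t$. Hence $W$ is a Wiener process for the augmented filtration of $(q,\hat q,W)$. Also $q(0)=\hat q(0)$.

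The bound (3) passes to the limit. For closed events depending on a bounded interval, apply the portmanteau theorem to shrinking open neighbourhoods. Regularity of measures then gives the bound for all Borel events.

We next verify (2). Fix an observable and rational times $s<t$. On the event $q([s,t])|_I\subset U$, this compact set has positive distance from $U^c$. The same is true of $q_n([s,t])|_I$, uniformly for large $n$. On this event, $F(q_n)$, $\mathcal KF(q_n)$ and $\Delta F(q_n)$ converge uniformly on $[s,t]$. Since $\dot\theta_{h_n}\to1$ weak-$*$ in $L^\infty$, the drift in (6) converges to that in (2).

For the stochastic integral, multiply $DF$ by a continuous cutoff that vanishes off $U$ and equals one at distance at least $1/k$ from $U^c$. Call the product $H$. It is bounded and continuous, with values in the dual of $H^{-2/3}(I)$. We claim that
$$\int_s^tH(q_n)\,d(W_n\circ\theta_{h_n})\longrightarrow\int_s^tH(q)\,dW\quad\text{in probability}.$$
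Left Riemann sums on any fixed partition converge almost surely. By Itô's isometry and $\dot\theta_{h_n}\le2$, their errors tend to zero in mean square as first $n\to\infty$ and then the mesh tends to zero. This proves the claim. Locality of stochastic integrals lets us remove the cutoff by taking $k\to\infty$. Continuity extends (2) to all $s<t$.

Thus $q$ is admissible, and so is $\hat q$. By Section 5 they coincide. By (T4), the original sequence converges in probability. Its limit is adapted, by right continuity of the filtration. The same limiting argument on the original space shows that it is admissible. ∎

**Lemma 9.** The scheme $q^{h,\ell}$ is an $(h,\ell)$-solution with $B=\|u_0\|_2^2/2$. For $t>0$, put $s=\sigma(\theta_h(t))$. The density $f_t$ of $q^{h,\ell}(t)$ with respect to periodic white noise of variance $s$ satisfies
$$\|f_t\|_{L^p}\le\exp\frac{(p-1)\|u_0\|_2^2}{2s},\qquad1<p<\infty.\tag{29}$$

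*Proof.* On a noise step, (6) is Itô's formula in the Hilbert space $H^{-2/3}(I)$, localized to $U$. On a KdV step, approximate the starting value by smooth periodic functions. By (T1), the smooth solutions converge uniformly in $H^{-2/3}$. They satisfy the chain rule, which passes to the limit because $\mathcal KF$ is continuous.

Fix $\eta>0$. During the first noise step, the law is periodic white noise translated by $u_0^\ell$. The Cameron–Martin formula gives
$$\|f_t\|_{L^{1+\eta s}}=\exp\big(\eta\|u_0\|^2_{L^2(-\ell,\ell)}/2\big).$$
The left side, with $s=\sigma(\theta_h(t))$, is constant during KdV steps by (T2). It is nonincreasing during later noise steps by (T3). For a given $t$, choose $\eta=(p-1)/s$ to obtain (29). The case $p=2$ and Cauchy–Schwarz give the required form of (3). ∎

*Proof of (a), (c), (d) and (e).* Lemma 9 and Proposition 8 show that $q^{h,\ell}$ converges to an admissible solution along any sequence with $h\to0$ and $\ell\to\infty$. The limit is adapted to the filtration of $\mathsf w$ and $W$. Section 5 gives uniqueness, and Corollary 3 gives path regularity. This proves (a) and the first assertion of (e).

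If $\nu=0$, the proof of Lemma 9 shows that the periodic KdV solutions are $(0,\ell)$-solutions with the same $B$. Proposition 8 gives the rest of (e).

For (c), let $H$ be a bounded continuous function on $X$ depending only on a bounded interval. Passing to the limit in (29) gives
$$|\mathbb EH(q(t))|\le\exp\Big(\frac{(p-1)\|u_0\|_2^2}{2\sigma(t)}\Big)\|H\|_{L^{p/(p-1)}(\mu_{\sigma(t)})}.$$
Such functions determine measures and are dense in $L^{p/(p-1)}(\mu_{\sigma(t)})$. Duality proves (c).

Finally, a weakly convergent sequence in $L^2$ is bounded in $L^2$ and converges in $X$. By (c), the corresponding solutions have a common $B$. Proposition 8 with $h_n=0$ and $\ell_n=\infty$, together with uniqueness, proves (d). ∎

## 7. The equation in distributions

We prove (b) by a commutator argument of Constantin–E–Titi type [CET]. Rescale as in Section 4 with $t_0=0$, and stop the process as in Section 5. By (15), it suffices to prove the identity up to the stopping time, for fixed large $L$ and $\phi\in C_c^\infty(-L,L)$. Up to that time, $v$ is bounded in $C^{2/5}$.

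Put $v_\eta=\rho_\eta*v$ and $q^\eta=v_\eta'+2v_\eta+v_\eta^2$. Near the support of $\phi$,
$$\|v_\eta'\|_\infty\lesssim\eta^{-3/5},\qquad\|\rho_\eta*(v^k)-v_\eta^k\|_\infty\lesssim\eta^{4/5}\quad(k=2,3).\tag{30}$$
For the second estimate, expand $v(x-y)^k$ about $v_\eta(x)$. The linear term has zero average against $\rho_\eta(y)$.

Mollifying (10) therefore gives
$$dv_\eta=\big(\mathsf V(v_\eta)+E_\eta'+\rho_\eta*R(v)\big)dt+\tilde\nu\,\rho_\eta*G_v\,dW,\qquad\|E_\eta\|_\infty\lesssim\eta^{4/5}.$$
Let $P_\eta=\partial+2+2v_\eta$ and $\Gamma^\eta(x)=\int_I\big((\rho_\eta*G_v(\cdot,y))(x)\big)^2dy$. By Itô's formula and (9),
$$dq^\eta=\Big[\mathsf K(q^\eta)+P_\eta E_\eta'+P_\eta(\rho_\eta*R(v))+\tilde\nu^2\Gamma^\eta\Big]dt+\tilde\nu P_\eta(\rho_\eta*G_v\,dW).$$

Test this identity against $\phi$. After integration by parts, (30) shows that the term containing $E_\eta$ is $O(\eta^{1/5})$. The next two terms converge boundedly to
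$$\big\langle(\partial+2+2v)R(v)+\tilde\nu^2\Gamma_v,\phi\big\rangle=0.$$
Since $(\partial+2+2v)G_v={\rm Id}$, the stochastic integrand converges boundedly in $L^2(I)$ to $\tilde\nu\phi$. Doob's inequality gives convergence of the stochastic integral, uniformly in time in probability.

Finally, (30) gives $q^\eta-\rho_\eta*\tilde q=O(\eta^{4/5})$ and $q^\eta=O(\eta^{-3/5})$. Hence $q^\eta\to\tilde q$ in distributions, uniformly in time, and
$$(q^\eta)^2-(\rho_\eta*\tilde q)^2=O(\eta^{1/5}).$$
Letting $\eta\to0$ and undoing the scaling proves (b). This completes the proof of the Theorem. ∎

## References

[BIT] A. Babin, A. Ilyin, E. Titi, *On the regularization mechanism for the periodic Korteweg–de Vries equation*, Comm. Pure Appl. Math. 64 (2011).

[Bo] J. Bourgain, *Invariant measures for NLS in infinite volume*, Comm. Math. Phys. 210 (2000).

[BS] B. Bringmann, G. Staffilani, *Invariant Gibbs measures for the one-dimensional quintic nonlinear Schrödinger equation in infinite volume*, arXiv:2505.22478.

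[CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

[CG] J. Chen, F. Gu, *The well-posedness of stochastic Korteweg–de Vries equations revisited*, arXiv:2606.31155.

[DDT] A. de Bouard, A. Debussche, Y. Tsutsumi, *White noise driven Korteweg–de Vries equation*, J. Funct. Anal. 169 (1999).

[DL] R. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

[GK] I. Gyöngy, N. Krylov, *Existence of strong solutions for Itô's stochastic equations via approximations*, Probab. Theory Related Fields 105 (1996).

[GOT] D. Greco, T. Oh, K. Tsugawa, *Unconditional well-posedness of the stochastic Korteweg–de Vries equation on the real line*, arXiv:2607.07624.

[GP] M. Gubinelli, N. Perkowski, *Energy solutions of KPZ are unique*, J. Amer. Math. Soc. 31 (2018).

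[KMV] R. Killip, J. Murphy, M. Vişan, *Invariance of white noise for KdV on the line*, Invent. Math. 222 (2020).

[KO] S. Kwon, T. Oh, *On unconditional well-posedness of modified KdV*, Int. Math. Res. Not. (2012).

[KT] T. Kappeler, P. Topalov, *Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$*, Duke Math. J. 135 (2006).

[Mi] R. Miura, *Korteweg–de Vries equation and generalizations. I*, J. Math. Phys. 9 (1968).

[Ne] E. Nelson, *The free Markoff field*, J. Funct. Anal. 12 (1973).

[Oh] T. Oh, *Periodic stochastic Korteweg–de Vries equation with additive space-time white noise*, Anal. PDE 2 (2009).

[OQS] T. Oh, J. Quastel, P. Sosoe, *Global dynamics for the stochastic KdV equation with white noise as initial data*, arXiv:2308.04576.

[Ou] Z. Ouyang, *Unconditional uniqueness of KdV and mKdV Green solutions at low regularity*, arXiv:2611.09885.

[QV] J. Quastel, B. Valkó, *KdV preserves white noise*, Comm. Math. Phys. 277 (2008).

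[TT] H. Takaoka, Y. Tsutsumi, *Well-posedness of the Cauchy problem for the modified KdV equation with periodic boundary condition*, Int. Math. Res. Not. (2004).
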